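\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\begin{document}

\title[Torsion order of moduli spaces]{Stable irrationality and torsion order of moduli spaces of $\text{PGL}(r)$--bundles over a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be any smooth projective curve of genus $g\geq 3$ in characteristic zero. We prove that, for all but finitely many $r$, no component of the moduli space of stable $\text{PGL}(r)$--bundles on $X$ is stably rational. For $g\geq 10$, the torsion order of each component is divisible by $r$ up to a factor bounded in terms of $X$. We also bound from below the degrees of unirational parametrizations, by a power of $r$ whose exponent tends to infinity with $g$.
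\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $X$ be a smooth connected projective curve of genus $g\geq 3$ over an algebraically closed field $k$ of characteristic zero. For $r\geq 2$ and $i\in\Z/r\Z$, denote by $N(r)_i$ the coarse moduli space of stable $\text{PGL}(r)$--bundles on $X$ of topological type $i$. It is a unirational variety. If $\xi$ is a line bundle of degree congruent to $i$, then
$$
N(r)_i\,=\,M(r,\xi)/\Gamma\, ,
$$
where $M(r,\xi)$ parametrizes stable vector bundles of rank $r$ and determinant $\xi$, and $\Gamma$ is the $r$--torsion of the Jacobian.

King and Schofield proved that $M(r,\xi)$ is rational when $r$ and $i$ are coprime \cite{KS}. The question studied here is whether $N(r)_i$ is rational. Biswas and Hogadi computed the Brauer group of its smooth locus, and showed that the universal projective bundle gives a class of order $r$ there \cite{BH}. This does not obstruct rationality: by a theorem of Biswas, Hogadi and Holla, a smooth projective model of $N(r)_i$ has trivial Brauer group \cite{BHH}. Nevertheless, the following holds.

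\begin{theorem}\label{thm1}
For all but finitely many $r$, none of the varieties $N(r)_i$ is retract rational. In particular, none of them is stably rational.
\end{theorem}

The curve is not assumed to be general, and the coprime case is included.

The \emph{torsion order} of a unirational variety with smooth projective model $V$ is the least positive integer that kills the degree zero part of $\CH_0(V_E)$ for all fields $E\supset k$ (see \cite{CL}). It is a stable birational invariant, and it equals $1$ for retract rational varieties \cite[Lemme 1.5]{CP}. Put
$$
\kappa\,:=\,2+\min_{w\geq 1}\Big(w+\Big\lfloor\frac{2g-2}{w}\Big\rfloor\Big)\,\leq\,3+2\sqrt{2g-2}\, ,
$$
where $w$ runs over the integers. Taking $w=4$ shows that $\kappa\leq g$ if $g\geq 10$. Theorem \ref{thm1} follows from part (i) of the next theorem, which is proved in Section \ref{sec5}.

\begin{theorem}\label{thm2}
There is an integer $c\geq 1$, depending only on $X$, with the following properties. Let $n$ be the torsion order of $N(r)_i$.
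\begin{enumerate}
\item[(i)] The rank $r$ divides $c\,n^5$.
\item[(ii)] If $g\geq 10$, then $r$ divides $c\,n$.
\item[(iii)] If $g\geq 10$, and $d$ is the degree of a generically finite dominant rational map from a projective space to $N(r)_i$, then $r^{\lfloor g/\kappa\rfloor}$ divides $c\,d$.
\end{enumerate}
\end{theorem}

For comparison with (iii), in the coprime case the quotient map from $M(r,\xi)$ is a parametrization of degree $r^{2g}$. Our bounds are explicit at odd primes of good reduction (Remark \ref{rem}). The method says nothing about genus two, about the finitely many remaining ranks, or about $M(r,\xi)$ itself in the non--coprime case.

The proof is $p$--adic. A projective bundle over a valued field $F$ has a Brauer class on $X_F$. Differentiating this class along $F$ gives holomorphic forms on $X$, well defined modulo the $p$--part of $r$. When the bundle degenerates, the residue of the class determines a holomorphic form $\sigma$, and the derivatives in all but one direction must almost vanish at the zeros of $\sigma$. They are therefore almost proportional to $\sigma$. It follows that an exterior product of at least three derivatives is an approximate invariant of rational equivalence (Sections \ref{sec2} and \ref{sec3}). In Section \ref{sec4} we construct a bundle for which this product is large.

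Differential forms in residue characteristic $p$ were used to disprove rationality by Koll\'ar \cite{Ko}, and stable rationality by Totaro \cite{To}. They were used to detect $p$--torsion cohomology classes by Bloch and Esnault \cite{BE} and by Bright and Newton \cite{BN}. Erol and Valloni \cite{EV} produce unramified forms in characteristic $p$ by an estimate of a similar shape, in which one large factor forces the others to be small. The homomorphism in Lemma \ref{lem-exp} is a version of Kurihara's exponential \cite{Ku}.

\section{Differential forms on a $p$--adic curve}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} we take $k=\C_p$, with $|p|=1/p$. The valuation ring of a valued field $K$ is written $\sO_K$, and $\sO=\sO_k$. Fix an embedding $X\subset\PP^N$. We speak of \emph{good reduction} if the closure $\mathcal X$ of $X$ in $\PP^N_{\sO}$ is smooth over $\sO$.

The notation $A\ll B$ means that $A\leq CB$ for a constant $C$ which depends only on $X\subset\PP^N_{\C_p}$, \emph{and which equals $1$ in the case of good reduction}.

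\subsection{The base fields}
Let $F$ be the completion of $k(T_1,\dots,T_g)$ for the Gauss norm. The letters $F'$, $F''$ always denote finite extensions of $F$. We have $|F'^*|=|k^*|$, and $F'$ has an orthonormal basis over $F$ by the stability theorem \cite[3.6.2 and 5.3.2]{BGR}.

The continuous derivations $\partial/\partial T_j$ extend uniquely to $F'$, and define
$$
d\,:\,F'\,\longrightarrow\,\Omega_{F'}\,:=\,\bigoplus_jF'\,dT_j\, .
$$
Let $\Omega^\circ_{F'}$ be the $\sO_{F'}$--module generated by the forms $\dlog a=da/a$. It is also generated by the $dT_j$ and the differentials of an orthonormal basis, so it is a lattice. Its dual $\Der^\circ(F')$ consists of $k$--derivations satisfying $|\partial a|\leq|a|$. We give $\Omega^j_{F'}=\bigwedge^j\Omega_{F'}$ the norm with unit ball $\bigwedge^j\Omega^\circ_{F'}$. The norm of a form does not increase when the field is enlarged.

The map $\dlog:K^M_j(F')\to\Omega^j_{F'}$ on Milnor $K$--theory takes norms to traces, because over a Galois closure both are sums of conjugates.

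\begin{lemma}\label{lem-tr}
For $F''\supset F'$ and $\omega\in\Omega^j_{F''}$, we have $\|\Tr_{F''/F'}\omega\|\leq\|\omega\|$.
\end{lemma}

\begin{proof}
After scaling by $k^*$, it suffices to show that $\|\Tr(a\eta)\|\leq 1$ for $a\in\sO_{F''}$ and $\eta=\dlog a_1\wedge\dots\wedge\dlog a_j$. Let $z$ be a variable. The norm of $\{1+za,a_1,\dots,a_j\}$ is a sum of symbols over $F'(z)$. Evaluate its $\dlog$ on $z\,\partial/\partial z$ and on $\partial_1,\dots,\partial_j\in\Der^\circ(F')$. We find that
$$
\Tr\Big(\frac{za}{1+za}\,\eta(\partial_1,\dots,\partial_j)\Big)\,\in\,F'(z)
$$
has Gauss norm at most $1$. This function has a denominator in $1+z\sO_{F'}[z]$, so its Taylor coefficients are integral. The coefficient of $z$ is $\Tr(a\eta)(\partial_1,\dots,\partial_j)$.
\end{proof}

\subsection{Discs}
Choose equations for $X$ with coefficients in $\sO$. By smoothness and the Nullstellensatz, there is a nonzero $\delta\in\sO$ such that, at every integral point of every standard affine chart of $X$, some Jacobian minor of size $N-1$ has absolute value at least $|\delta|$. In the case of good reduction we arrange that $\delta=1$.

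Partition $X(k)$ into open balls $U$ of radius $|\delta|$ for the standard ultrametric on $\PP^N(k)$. There are infinitely many of them. In each $U$ choose a point $P$, a chart with coordinates $x_1,\dots,x_N$ in which $P$ is integral, and a largest minor at $P$. Suppose that this minor omits $x_1$, and put $x=(x_1-x_1(P))/\delta$. By Hensel's lemma, $x$ identifies $U$ with the open unit disc, and
$$
x_j\,\in\,x_j(P)+\delta x\,\sO[[x]]\qquad\text{for all } j\, .
$$

By a \emph{disc} we mean $D=D(a,\rho)=\{|x-a|\leq\rho\}\subset U$, where $a\in k$, $|a|<1$ and $0<\rho<1$. It defines the Gauss absolute value $|\cdot|_D$ on $F'(X)$. For a rational form put $\|f\,dx\|_D=\rho\,|f|_D$. Extend each $\partial\in\Der^\circ(F')$ to $F'(X)$ so that it kills $k(X)$. It then acts on power series coefficientwise. Writing $\dlog_X$ for the logarithmic differential relative to $F'$, we have
\begin{equation}\label{e-contr}
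|\partial f/f|_D\leq 1\qquad\text{and}\qquad\|\dlog_Xf\|_D\leq 1\qquad (f\in F'(X)^*)\, .
\end{equation}

Let $H=H^0(X,\Omega^1_X)$ and $H_{F'}=H\otimes_kF'$. For $\theta\in H_{F'}$, let $\|\theta\|_U=\sup_{D\subset U}\|\theta\|_D$; this is the supremum of the absolute values of the Taylor coefficients of $\theta/dx$. On each chart a regular form is a combination of the $dx_j$ with polynomial coefficients. So we can fix a basis of $H$ whose maximum norm satisfies $\|\theta\|_U\leq\|\theta\|$ for all $U$. In the case of good reduction we use a basis of $H^0(\mathcal X,\Omega^1_{\mathcal X/\sO})$. Exterior powers and tensor products carry the induced maximum norms. Finally, $\Res_U$ denotes the sum of the residues at the points of $U$.

\begin{lemma}\label{lem-disc}
Let $\theta\in H_{F'}$ and $0\neq\sigma\in H$.
\begin{enumerate}
\item[(a)] For every $U$ we have $\|\theta\|\ll\|\theta\|_U$.
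\item[(b)] Put $f=\theta/\sigma$ and $M=\sup_{U,\,n\geq0}|\Res_U(x^nf\,dx)|$. Then the distance from $\theta$ to $F'\sigma$ is $\ll\|\sigma\|M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A nonzero holomorphic form vanishes to order at most $2g-2$, so $H\otimes\sO_X$ is a subbundle of the bundle of $(2g-2)$--jets of $\Omega^1_X$. On each affine chart choose a retraction. It expresses the coordinates of $\theta$ by fixed differential operators, built from finitely many regular vector fields. These have the form $\phi\,d/dx$, where the Taylor coefficients of $\phi$ are bounded independently of $U$. This gives a uniform constant. In the case of good reduction $\|\theta\|_U=\|\theta\|$, since a nonzero form on the special fibre has nonzero Taylor series.

(b) Fix points $P_1,\dots,P_{4g}$ in distinct balls $U_1,\dots,U_{4g}$. For $a\neq b$, fix a form $\omega_{ab}$ whose only poles are simple ones at $P_a$ and $P_b$, with residues $1$ and $-1$. Its Taylor coefficients on the balls $U\neq U_a,U_b$ are uniformly bounded. Indeed, from fixed finite sets of integral linear forms vanishing at $P_a$ and at $P_b$ we can choose $L$ and $L'$, respectively, of absolute value at least $|\delta|$ at the centre of $U$. Then $LL'\omega_{ab}$ is regular on the chart, while $1/L$ and $1/L'$ have coefficients bounded by $|\delta|^{-1}$.

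At least $2g+2$ of the balls $U_a$ contain no zero of $\sigma$. For two such indices, the residue theorem for $f\omega_{ab}$ gives $|f(P_a)-f(P_b)|\ll M$. Fix one such $b$. The value of $(\theta-f(P_b)\sigma)/dx$ at each of these $P_a$ is then $\ll\|\sigma\|M$. Evaluation at more than $2g-2$ points is injective on $H$, and only finitely many sets of points occur, so the assertion follows. In the case of good reduction the $\omega_{ab}$ can be chosen integral, and the evaluation maps are injective on the special fibre. Hence the constant is $1$.
\end{proof}

Fix integers $\ell$ and $w$, with $3\leq\ell\leq g$ and $w\geq1$, such that
\begin{equation}\label{e-e}
e\,:=\,\min\Big\{1,\ \frac{\ell-2-\lfloor(2g-2)/w\rfloor}{w}\Big\}\,>\,0\, .
\end{equation}

\begin{prop}\label{prop-wedge}
Let $0<\tau\leq1$, and let $\sigma\in H$ and $\theta_0,\dots,\theta_{\ell-2}\in H_{F'}$ have norms $\ll1$. Assume that
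$$
\|\theta_j\|_D\,\leq\,\max\{\|\sigma\|_D,\,\tau\}
$$
for all discs $D$ and all $j\geq1$. Then $\|\sigma\wedge\theta_0\wedge\dots\wedge\theta_{\ell-2}\|\ll\tau^e$.
\end{prop}

\begin{proof}
This is clear if $\|\sigma\|\leq\tau$. So assume that $t:=\tau/\|\sigma\|<1$.

Let $U$ be a ball containing zeros $a_1,\dots,a_\nu$ of $\sigma$, listed with multiplicity. Any two discs are nested or disjoint, so we can number the zeros in such a way that those lying in any given disc are consecutive. Put
$$
h=\prod_{j}(x-a_j)\, ,\qquad Q=\prod_{w\mid j}(x-a_j)\, .
$$
For $D=D(a,\rho)$ we have $\|\sigma\|_D=\|\sigma\|_U\,\rho\,|h|_D$. For each zero $a$, let $D_a=D(a,\rho_a)$ be the disc determined by $\rho_a|h|_{D_a}=t$. Two of these discs are equal or disjoint. Lemma \ref{lem-disc}(a) gives $\tau\ll\|\sigma\|_{D_a}\leq\tau$, and hence $|\theta_j/\sigma|_{D_a}\ll1$ for $j\geq 1$. The sum of the residues of a form in a disc $D$ is bounded by $\|\cdot\|_D$. Therefore
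\begin{equation}\label{e-mom}
\big|\Res_U\big(R\,(\theta_j/\sigma)\,dx\big)\big|\,\ll\,\max_a\,\rho_a|R|_{D_a}\qquad(R\in\sO[x],\ j\geq1)\, .
\end{equation}

Let $n_h(s)$ and $n_Q(s)$ be the numbers of roots of $h$ and $Q$ in $D(a,s)$. By the choice of numbering,
$$
1+n_Q(s)\,\geq\,1+\lfloor n_h(s)/w\rfloor\,\geq\,(1+n_h(s))/w\, .
$$
Integrating against $ds/s$ from $\rho_a$ to $1$ gives
\begin{equation}\label{e-Q}
\rho_a|Q|_{D_a}\,\leq\,(\rho_a|h|_{D_a})^{1/w}\,=\,t^{1/w}\, .
\end{equation}

The polynomials $x^n$ with $n<\deg Q$, together with the $x^nQ$ with $n<\nu-\deg Q$, form a basis of $\sO[x]/(h)$. Let $R$ run over these bases, for all the balls $U$ containing a zero of $\sigma$. The functionals $\theta\mapsto\Res_U(R\,(\theta/\sigma)\,dx)$ define a linear map
$$
\mu\,:\,H_{F'}/F'\sigma\,\longrightarrow\,(F')^{2g-2}\, .
$$
As $h\,\theta/\sigma$ is regular on $U$, Lemma \ref{lem-disc}(b) says that $\|\overline\theta\|\ll\|\sigma\|\,\|\mu(\overline\theta)\|$ for the quotient norm. By the theory of elementary divisors, the corresponding inequality holds for exterior powers of $\mu$.

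Let $j\geq1$. By \eqref{e-mom} and \eqref{e-Q}, every coordinate of $\mu(\overline\theta_j)$ is $\ll1$, and outside a fixed set of at most $\lfloor(2g-2)/w\rfloor$ positions the coordinates are $\ll t^{1/w}$. Expanding minors, we get
$$
\|\overline\theta_1\wedge\dots\wedge\overline\theta_{\ell-2}\|\,\ll\,\|\sigma\|^{\ell-2}\,t^{e}\, .
$$
The norm in the statement is therefore $\ll\|\sigma\|^{\ell-1}t^e\ll\tau^e$.
\end{proof}

\subsection{The Hodge--Tate map}
Take a class in $H^1_{\text{\'et}}(X,\Z_p(1))$, and let $u^{(n)}\in k(X)^*$ represent its reduction modulo $p^n$. Then $u^{(n+1)}/u^{(n)}$ is a $p^n$--th power, so by \eqref{e-contr} the forms $\dlog_Xu^{(n)}$ are a Cauchy sequence for every $\|\cdot\|_D$. We need three known facts.
\begin{itemize}
\item The limit is a holomorphic form, the image of the class under the Hodge--Tate map (\cite{Co}, \cite[Proposition 3.23 and Lemma 3.24]{Sc}).
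\item These forms span $H$, by the Hodge--Tate decomposition \cite{Ta}, \cite{Fo}.
\item If $X$ has good reduction and $p$ is odd, their $\sO$--span contains $p^{1/(p-1)}H^0(\mathcal X,\Omega^1_{\mathcal X/\sO})$ \cite[Th\'eor\`eme 3]{Fa}.
\end{itemize}

Fix a basis of $H^1_{\text{\'et}}(X,\Z_p(1))$, with images $\sigma_1,\dots,\sigma_{2g}\in H$. Lemma \ref{lem-disc}(a) gives $\|\sigma_j\|\ll1$. After renumbering, $\Delta:=\|\sigma_1\wedge\dots\wedge\sigma_g\|$ is positive, and
\begin{equation}\label{e-Delta}
\Delta\,\geq\,|p|^{g/(p-1)}\qquad\text{if $X$ has good reduction and $p$ is odd.}
\end{equation}

Now let $q=p^m>1$ be the largest power of $p$ dividing $r$. Choose $u_1,\dots,u_{2g}\in k(X)^*$ representing the induced basis of $H^1_{\text{\'et}}(X,\mu_q)$. For every disc $D$,
\begin{equation}\label{e-HT}
\|\dlog_Xu_j-\sigma_j\|_D\,\leq\,|q|\, .
\end{equation}
Neither the $\sigma_j$ nor the constants implied by $\ll$ depend on $r$.

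\section{Zero--cycles on the moduli space}\label{sec3}

Fix compatible roots of unity in $k$. Let $(a,b)_s$ be the Brauer class of the symbol algebra of degree $s$, and put $(a,b)=(a,b)_q$. For a field $E\supset k$, the Merkurjev--Suslin theorem identifies $K_2(E)/q$ with $\Br(E)[q]$. For this, and for residues and Weil reciprocity in Milnor $K$--theory, see \cite[Chapters 7 and 8]{GS}.

Call a tuple $b=(b_1,\dots,b_{2g})\in(E^*)^{2g}$ \emph{admissible} if there is $\alpha_0\in\Br(E)[q]$ such that the index of
\begin{equation}\label{e-alpha}
\alpha_0+\sum_j(b_j,u_j)\,\in\,\Br(E(X))
\end{equation}
divides $q$. This depends only on $b$ modulo $q$--th powers.

A $\text{PGL}(r)$--bundle $P$ on $S\times X$ has a class in $H^2_{\text{\'et}}(S\times X,\mu_r)$. The $p$--primary part of this class has a K\"unneth component $\sum_jb_j\cup u_j$, which defines
$$
b(P)\,\in\,H^1_{\text{\'et}}(S,\mu_q)^{2g}\, .
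$$
For $S=\Spec E$ the tuple $b(P)$ is admissible. Indeed, the K\"unneth component coming from $H^2(X)$ dies in the Brauer group, so the $p$--primary part of the Brauer class of $P$ has the form \eqref{e-alpha}.

For $b\in(F'^*)^{2g}$ define
$$
\Theta_b=\sum_j\dlog b_j\otimes\sigma_j\, ,\qquad
I(b)=\sum_{|A|=\ell}\dlog b_A\otimes\sigma_A\ \in\ \Omega^\ell_{F'}\otimes\textstyle\bigwedge^\ell H\, .
$$
Here $A$ runs over subsets of $\{1,\dots,2g\}$, and the subscript $A$ denotes the exterior product in increasing order. Thus
$$
I(b)(\partial_1,\dots,\partial_\ell)\,=\,\Theta_b(\partial_1)\wedge\dots\wedge\Theta_b(\partial_\ell)\, .
$$
Multiplying the $b_j$ by $q$--th powers changes $I(b)$ by a tensor of norm $\ll|q|$.

For $\partial\in\Der^\circ(F')$, the formula
$$
\lambda_\partial\{y,z\}\,=\,\frac{\partial y}{y}\,\dlog_Xz-\frac{\partial z}{z}\,\dlog_Xy
$$
defines a homomorphism from $K_2(F'(X))$ to the rational forms on $X_{F'}$. It kills $K_2(F')$. By \eqref{e-contr},
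\begin{equation}\label{e-lambda}
\|\lambda_\partial(\gamma)\|_D\,\leq\,1\qquad\text{for all $\gamma$ and all $D$.}
\end{equation}

\begin{prop}\label{prop-res}
Let $b$ be admissible over $F'((t))$, and let $\overline b_j\,t^{n_j}$ be the leading term of $b_j$. Put $\sigma=\sum_jn_j\sigma_j$. Then the tensor
$$
J\,=\,\sum_{|B|=\ell-1}\dlog\overline b_B\otimes(\sigma\wedge\sigma_B)
$$
has norm $\ll|q|^e$.
\end{prop}

\begin{proof}
Write $\alpha_0=\overline\alpha_0+(t,b_0)$, with $\overline\alpha_0\in\Br(F')[q]$ and $b_0\in F'^*$. Over $F'(X)((t))$, the class \eqref{e-alpha} equals $\beta+(t,u)$, where
$$
\beta=\overline\alpha_0+\sum_j(\overline b_j,u_j)\, ,\qquad u=b_0\prod_ju_j^{n_j}\, .
$$
Let $s$ be the order of $u$ modulo $q$--th powers. The $u_j$ are independent modulo $q$--th powers over the algebraic closure of $F'$, so $q/s$ divides every $n_j$. It follows that $b_0^s$ is a $q$--th power in $F'$, whence $b_0=a^{q/s}$ for some $a\in F'^*$. Therefore
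$$
u=v^{q/s}\, ,\qquad v=a\prod_ju_j^{n'_j}\, ,\qquad n'_j=n_js/q\, .
$$

The extension $L=F'(X)(v^{1/s})$ is cyclic of degree $s$. By Nakayama's index formula \cite[Theorem 5.15]{JW},
$$
\ind\big(\beta+(t,u)\big)\,=\,s\cdot\ind(\beta_L)\, .
$$
The left side divides $q$, so $L$ splits $(q/s)\beta$. Hence $(q/s)\beta=(v,f)_s=(q/s)(v,f)$ for some $f\in F'(X)^*$. By the Merkurjev--Suslin theorem,
$$
\frac qs\Big(\sum_j\{\overline b_j,u_j\}-\{v,f\}\Big)\,\in\,K_2(F')+qK_2(F'(X))\, .
$$

Take $\partial\in\Der^\circ(F')$ with $\partial a=0$. Then $\partial v=0$, so $\lambda_\partial\{v,f\}=-(\partial f/f)\dlog_Xv$. Put $\sigma'=\sum_jn'_j\sigma_j$. Apply $\lambda_\partial$ to the last display, and divide by $q/s$. From \eqref{e-contr}, \eqref{e-HT} and \eqref{e-lambda} we obtain
\begin{equation}\label{e-small}
\|\Theta_{\overline b}(\partial)\|_D\,\leq\,\max\{\|\sigma'\|_D,\,|s|\}\qquad\text{for all $D$.}
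\end{equation}

The lattice $\Der^\circ(F')$ has a basis in which at most one element fails to kill $a$. The value of $J$ on $\ell-1$ distinct elements of this basis is
$$
\frac qs\ \sigma'\wedge\Theta_{\overline b}(\partial_0)\wedge\dots\wedge\Theta_{\overline b}(\partial_{\ell-2})\, ,
$$
and we may assume that $\partial_1,\dots,\partial_{\ell-2}$ satisfy \eqref{e-small}. By Proposition \ref{prop-wedge} with $\tau=|s|$, this value has norm $\ll|q/s|\,|s|^e\leq|q|^e$.
\end{proof}

Let $N^0\subset N(r)_i$ be the dense open subset of bundles without nontrivial automorphisms. It is smooth, and there is a universal bundle on $N^0\times X$ \cite{BH}. Let $\widetilde N$ be a smooth projective compactification of $N^0$. Each field--valued point $y$ of $N^0$ has an admissible tuple $b(y)$, defined modulo $q$--th powers. For a zero--cycle $z=\sum m_y[y]$ on $N^0_{F'}$, put
$$
I(z)\,=\,\sum_ym_y\Tr_{F'(y)/F'}I(b(y))\, .
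$$
By Lemma \ref{lem-tr}, this is well defined up to a tensor of norm $\ll|q|$.

\begin{prop}\label{prop-cycle}
If $z$ is rationally equivalent to zero on $\widetilde N_{F'}$, then $\|I(z)\|\ll|q|^e$.
\end{prop}

\begin{proof}
We use the moving lemma for the cycle complex of a smooth projective variety (\cite{Bl}, \cite[Part I, II.3.5.14]{Le}), applied to the closed set $\widetilde N\setminus N^0$. It shows that $z$ is a sum of cycles $\phi_*\,{\rm div}(f)$, where $Y$ is a smooth connected projective curve over $F'$, $f\in F'(Y)^*$, and $\phi:Y\to\widetilde N$ sends the generic point and the support of ${\rm div}(f)$ into $N^0$. By the ultrametric inequality, it suffices to treat one such cycle.

Let $b$ be the admissible tuple over $F'(Y)$ given by $\phi$. At each closed point $P\in Y$ choose a local parameter $t$. Let $\overline f_P\,t^{\nu_P}$ be the leading term of $f$, and let $\overline b_P$ and $J_P$ be as in Proposition \ref{prop-res}, over the residue field of $P$. Take the residue of $\{f,b_{j_1},\dots,b_{j_\ell}\}$ at $P$, apply $\dlog$, tensor with $\sigma_A$, and sum over all $A=\{j_1<\dots<j_\ell\}$. Up to a sign independent of $P$, the result is
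$$
\nu_P\,I(\overline b_P)-\dlog\overline f_P\wedge J_P\, .
$$
So Weil reciprocity gives
$$
\sum_P\nu_P\Tr I(\overline b_P)\,=\,\sum_P\Tr\big(\dlog\overline f_P\wedge J_P\big)\, .
$$
If $\nu_P\neq0$, then $\phi(P)\in N^0$ and $\overline b_P$ represents $b(\phi(P))$. Hence the left side is $I(\phi_*{\rm div}(f))$, up to a tensor of norm $\ll|q|$. The right side has norm $\ll|q|^e$ by Proposition \ref{prop-res} and Lemma \ref{lem-tr}.
\end{proof}

\section{A projective bundle with large invariant}\label{sec4}

\begin{lemma}\label{lem-exp}
Let $K$ be a complete valued extension of $k$, and take $\pi_0\in k^*$ with $|\pi_0|<|p|^{1/(p-1)}$. There is a homomorphism $\varepsilon:\Omega^1_{\sO_K/\sO}\to\Br(K)$ such that
$$
\varepsilon(a\,db)\,=\,(\exp(\pi_0ab),\,b)\qquad(a,b\in\sO_K,\ b\neq0)\, .
$$
\end{lemma}

\begin{proof}
We first show that $(\exp y,y)=0$ if $0<|y|<|p|^{1/(p-1)}$. For every $n$, this class equals $(\exp(p^ny),y)_{qp^n}$. The quotient $\exp(p^ny)/(1+p^ny)$ is congruent to $1$ modulo $p^{2n}$, so it is a $qp^n$--th power when $n$ is large. All elements of $k^*$ are $qp^n$--th powers as well. Hence
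$$
(\exp y,y)\,=\,(1+p^ny,\,-p^ny)_{qp^n}\,=\,0\, .
$$

Put $\langle a,b\rangle=(\exp(\pi_0ab),b)$ and $\langle a,0\rangle=0$. This is additive in $a$. The identity just proved gives $\langle a,b\rangle=-\langle b,a\rangle$, so it is additive in $b$ too. Clearly $\langle a,bc\rangle=\langle ac,b\rangle+\langle ab,c\rangle$, and $\langle a,b\rangle=0$ for $b\in\sO$. These are the defining relations of the abelian group $\Omega^1_{\sO_K/\sO}$.
\end{proof}

Fix $\pi\in k^*$ with $|\pi|<|p|^{1/(p-1)}$. The divisors of the $u_j$ are divisible by $q$, so the class
$$
\alpha\,:=\,\sum_{j=1}^g(\exp(\pi T_j),\,u_j)
$$
lies in $\Br(X_F)$. It vanishes at every point of $X(k)$.

\begin{prop}\label{prop-index}
The index of $\alpha$ over $F(X)$ divides $q$.
\end{prop}

\begin{proof}
First let $K$ be a complete valued extension of $F$, equipped with a $k$--embedding of $k(X)$. We claim that $\alpha$ is a single symbol over $K$.

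Write $\pi=\pi_0\pi_1$, with $|\pi_0|<|p|^{1/(p-1)}$ and $|\pi_1|<1$. Multiplying the $u_j$ by constants, we may assume that $|\pi_1|\leq|u_j|\leq1$ in $K$. Let $R=\sO_K\cap k(X)$, and put
$$
\omega_j=(\pi_1/u_j)\,du_j\,\in\,\Omega^1_{R/\sO}\, .
$$
Since $k$ is algebraically closed, the module $\Omega^1_{R/\sO}$ is torsion--free \cite[Theorem 6.5.20]{GR}. It has rank one over the valuation ring $R$. So there is an index $l\leq g$ such that $\omega_j=h_j\omega_l$, with $h_j\in R$, for all $j\leq g$. By Lemma \ref{lem-exp},
$$
\alpha_K\,=\,\varepsilon\Big(\sum_jT_j\omega_j\Big)\,=\,\Big(\exp\Big(\pi\sum_jT_jh_j\Big),\ u_l\Big)\, ,
$$
which proves the claim.

Now we use Mehmeti's local--global principle \cite{Me}. Let $V$ be a smooth variety over $F(X)$ with an action of a connected rational linear group $G$, such that $G(E)$ is transitive on $V(E)$ for every extension field $E$. The principle says that $V$ has a rational point if it has a point over the completion at every nontrivial rank one valuation that either extends the valuation of $F$ or is trivial on $F$.

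Let $B$ be an algebra of class $\alpha$ and of degree divisible by $q$. Take $G={\rm GL}_1(B)$, and let $V$ be the variety of right ideals of reduced dimension $q$. Then $V(E)\neq\emptyset$ if and only if $\ind(\alpha_E)$ divides $q$. The claim settles the valuations extending that of $F$. Any other valuation comes from a closed point $P$ of $X_F$, and over the completion $\alpha$ is the constant class $\alpha(P)$. If $P$ lies over a closed point of $X$, then $\alpha(P)=0$. Otherwise $P$ embeds $k(X)$ in $K=F(P)$, and the claim applies again.
\end{proof}

\begin{prop}\label{prop-point}
Every dense open subset of $N^0$ has an $F$--point $y$ such that
$$
\Big\|\,I(b(y))-\pi^\ell\sum_{A\subset\{1,\dots,g\},\ |A|=\ell}dT_A\otimes\sigma_A\,\Big\|\,\ll\,|q|\, .
$$
\end{prop}

\begin{proof}
By Proposition \ref{prop-index}, the class $\alpha$ is represented over $F(X)$ by an algebra of degree $r$. As $\alpha$ is unramified, a maximal order in this algebra is an Azumaya algebra on $X_F$. It defines a $\text{PGL}(r)$--bundle $P$. The fibre of the associated projective bundle over a point of $X(k)$ is split. An elementary transformation at an $F$--point of that fibre changes the topological type by one, and preserves the Brauer class. We may therefore assume that $P$ has type $i$.

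Let $b'=(\exp(\pi T_1),\dots,\exp(\pi T_g),1,\dots,1)$ and $b=b(P)$. Comparing Brauer classes gives
$$
\sum_j\{b_j/b'_j,\,u_j\}\,\in\,K_2(F)+qK_2(F(X))\, .
$$
Apply $\lambda_\partial$. By \eqref{e-HT}, \eqref{e-lambda} and Lemma \ref{lem-disc}(a), we get $\|\Theta_b-\Theta_{b'}\|\ll|q|$. Since $\Theta_{b'}=\pi\sum_{j\leq g}dT_j\otimes\sigma_j$, the stated estimate holds for $b(P)$.

It remains to move $P$ into the given open set. The stack of $\text{PGL}(r)$--bundles of type $i$ is smooth and irreducible, and $P$ lifts to an $F$--point of a smooth chart $S$ \cite[Th\'eor\`eme 6.3]{LM}. By the implicit function theorem, the $F$--points of any dense open subset of $S$ are dense in $S(F)$ for the topology defined by the valuation. The class of $b$ modulo $q$--th powers is locally constant in that topology. So there is a point $y$ in the given open set with $b(y)=b(P)$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec5}

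Let $k$ again be any algebraically closed field of characteristic zero. The torsion order and the set of degrees of unirational parametrizations do not change under extension of an algebraically closed base field. The curve $X$ comes from a smooth curve in $\PP^N_R$, for a finitely generated ring $R\subset k$. For every prime $p$ choose an embedding $R\subset\C_p$. For almost all $p$ we can, and do, choose it with image in $\sO_{\C_p}$, so that $X$ has good reduction. These choices do not depend on $r$.

Let $p$ divide $r$, put $m=v_p(r)$, and work over $\C_p$. Take $y$ as in Proposition \ref{prop-point}, and take $y_0\in N^0(\C_p)$. The tuple $b(y_0)$ is trivial. Suppose that
$$
n'\,([y]-[y_0])\,=\,0\qquad\text{in }\CH_0(\widetilde N_{F'})
$$
for an integer $n'$ and a finite extension $F'$ of $F$. Propositions \ref{prop-cycle} and \ref{prop-point} give
$$
\Big\|\,n'\pi^\ell\sum_AdT_A\otimes\sigma_A\,\Big\|_{F'}\,\ll\,p^{-em}\, .
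$$
Fix $A\subset\{1,\dots,g\}$ with $|A|=\ell$, and take the exterior product with $\sigma_{\{1,\dots,g\}\setminus A}$. This isolates one term, and we obtain
\begin{equation}\label{e-key}
|n'|\;|\pi|^\ell\,\Delta\;\|dT_A\|_{F'}\,\leq\,C_p\,p^{-em}\, ,
\end{equation}
where $C_p$ does not depend on $r$ or $\pi$, and $C_p=1$ in the case of good reduction.

Only two pairs $(\ell,w)$ will be used, and we take $C_p$ valid for both. Choose $\gamma_p\geq0$ with
$$
p^{\gamma_p}\,\geq\,C_p\,\Delta^{-1}\,p^{g/(p-1)}\, .
$$
By \eqref{e-Delta}, we may take $\gamma_p=2g/(p-1)$ at odd primes of good reduction. Thus $\gamma_p\to0$ as $p\to\infty$.

\begin{proof}[Proof of (i) and (ii)]
Apply \eqref{e-key} with $F'=F$ and $n'=n$. Here $\|dT_A\|_F=1$. Letting $|\pi|$ tend to $|p|^{1/(p-1)}$, we get
\begin{equation}\label{e-tors}
v_p(n)\,\geq\,e\,v_p(r)-\gamma_p\, .
\end{equation}
For $(\ell,w)=(g,2g-1)$, formula \eqref{e-e} gives $e=(g-2)/(2g-1)\geq1/5$. Since valuations of integers are integers,
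$$
v_p(r)\,\leq\,5v_p(n)+\lfloor5\gamma_p\rfloor\, .
$$
If $g\geq10$, take $\ell=\kappa$ and a value of $w$ attaining the minimum in the definition of $\kappa$. Then $e=1$, so $v_p(r)\leq v_p(n)+\lfloor\gamma_p\rfloor$. Both assertions therefore hold with
$$
c\,=\,\prod_pp^{\lfloor5g\gamma_p\rfloor}\, ,
$$
which is a finite product.
\end{proof}

\begin{proof}[Proof of (iii)]
Keep $\ell=\kappa$ and $e=1$, and put $h=\lfloor g/\kappa\rfloor$. The given map restricts to a finite \'etale morphism $W\to N^1$ of degree $d$, where $W$ is open in a projective space and $N^1$ is dense and open in $N^0$. Choose $y$ and $y_0$ in $N^1$. Write the fibre over $y$ as $\coprod_j\Spec F_j$.

Over $F_j$ both points lift to $W$, and the lifts can be joined by a line. Hence $[y]=[y_0]$ in $\CH_0(\widetilde N_{F_j})$, and \eqref{e-key} holds over $F_j$ with $n'=1$. Apply it to $h$ disjoint sets $A$, and use $\|dT_l\|_{F_j}\leq1$ for the remaining indices. The trace of $dT_1\wedge\dots\wedge dT_g$ from $F_j$ to $F$ is $[F_j:F]$ times that form. So Lemma \ref{lem-tr} gives
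$$
\big|[F_j:F]\big|\,\leq\,\|dT_1\wedge\dots\wedge dT_g\|_{F_j}\,\leq\,\big(C_p\,\Delta^{-1}|\pi|^{-\ell}p^{-m}\big)^h\, .
$$
The same bound holds for $|d|$, because $d=\sum_j[F_j:F]$. Letting $|\pi|$ tend to $|p|^{1/(p-1)}$, we conclude that
$$
h\,v_p(r)\,\leq\,v_p(d)+\lfloor h\gamma_p\rfloor\,\leq\,v_p(d)+v_p(c)\, .\qedhere
$$
\end{proof}

\begin{remark}\label{rem}
{\rm If $X$ has good reduction at an odd prime $p$, then \eqref{e-tors} shows that $N(r)_i$ is not retract rational as soon as
$$
\frac{g-2}{2g-1}\,v_p(r)\,>\,\frac{2g}{p-1}\, .
$$
For the Fermat quartic curve this applies, for instance, to $r=3^{16}$, $r=17^2$ and $r=37$.}
\end{remark}

\end{document}
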